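\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bm}{\mathbf m}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\jac}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
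\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\title{Closed orbit formulas for the Gompf invariant\\ and the quantum invariants of homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a combing of a punctured rational homology sphere $M$ whose bounded orbits form a hyperbolic saddle set. Every homotopy class of combings contains such a field. We count the finite collections of closed orbits of $X$ with a sign and with the weight $q^{\slk}e^{-sT}$, where $\slk$ is the self-linking number and $T$ is the total period. We prove that this count extends meromorphically to $s=0$ at every order in $q-1$, and that its value there is $\pm q^{p_1(X)/4}$ times the Ohtsuki series of $M$, where $p_1(X)$ is the Gompf invariant. When periods are replaced by symbolic lengths, the count also gives the Witten--Reshetikhin--Turaev invariants and, for integral homology spheres, Habiro's unified invariant.
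\end{abstract}

\section*{Introduction}
\renewcommand{\thetheorem}{\arabic{theorem}}

\subsection*{Context}

The invariant $\theta_G$ of R.~Gompf \cite{Go} is a homotopy invariant of the nowhere zero vector fields, or \emph{combings}, of a closed $3$-manifold whose Euler class is torsion. C.~Lescop expressed its variations as linking numbers \cite{Le1}. J.-M.~Magot extended it to manifolds with boundary, as an invariant $p_1$, and proved that it has degree two with respect to Lagrangian-preserving surgeries \cite{Ma}. One reason for this study is that $p_1$ comes together with the quantum invariants. For a combing $X$ of a punctured rational homology sphere $M$, the first perturbative Chern--Simons invariant is
$$\Theta(M,X)=6\lambda(M)+\tfrac14p_1(X),$$
where $\lambda$ is the Casson--Walker invariant in Casson's normalization \cite{Le2}.

A combing also generates a flow, and one may ask what these invariants count. The Euler characteristic counts zeros. By the work of J.~Franks and D.~Fried \cite{Fra,Fr1}, the Alexander polynomial and the Reidemeister torsion count closed orbits, and Fried proposed to read the torsion as the value at zero of a zeta function built on their periods \cite{Fr2}. In this article, we prove a formula of this kind for $\Theta$ and for all the higher terms of the $\mathfrak{sl}_2$ theory. The only new ingredients in the count are the linking numbers of the orbits.

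The closest earlier work is due to S.~Park \cite{Pa}. Building on a skein-valued count of Chauhan, Ekholm and Longhi, he weights the collections of closed orbits of the monodromy flow of a fibered knot of $S^3$ by their linking numbers. He conjectures that the result is the Gukov--Manolescu series of the knot, and he proves this for closures of homogeneous braids, by means of a state sum on a template. Our signs and linking weights are his. Our results concern invariants of closed manifolds, they hold for all rational homology spheres and all Smale combings, and the first one uses the true periods of the flow.

\subsection*{Conventions}

Throughout, $M$ is an oriented rational homology $3$-sphere, $h$ is the order of $H_1(M;\Z)$, and $\check M=M\setminus\{\infty\}$ is identified with $\R^3$ outside a compact set. A \emph{combing} is a smooth nowhere zero vector field $X$ on $\check M$ that equals $\partial_z$ outside a compact set. Close up all combings by the same nowhere zero field on a ball around $\infty$, and set $p_1(X)=\theta_G(M,X)-\theta_G(S^3,\partial_z)$. This is the relative invariant $p_1([\partial_z],[X])$ of \cite{Ma}. It lies in $\frac1h\Z$.

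The plane field $X^\perp=T\check M/\R X$ is oriented by $X$. If $\ell\subset X^\perp$ is a line field along a $1$-cycle $L$, then $\eu_X(L,\ell)$ is the Euler number of $X^\perp$, relative to $\ell$, over a rational $2$-chain bounded by $L$. If $\ell$ is a normal line field along a link $L$, then $\tw(L,\ell)$ is half the linking number of $L$ with its two-sided push-off along $\ell$.

We write $[n]=(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$ and $(q)_n=\prod_{j=1}^n(1-q^j)$. The integer $N>1$ is odd and prime to $h$, and $\zeta$ is a root of unity of order $N$. For $a\in\Z[1/2h]$, the power $\zeta^a$ is defined by reducing $a$ modulo $N$.

Let $\tau_\zeta(M)$ be the $SO(3)$ Witten--Reshetikhin--Turaev invariant, normalized so that $\tau_\zeta(S^3)=1$ and a positive twist acts by $\zeta^{(n^2-1)/4}$ on the $n$-dimensional color. The \emph{Ohtsuki series} $\tau_M(q)\in\Q[[q-1]]$ is characterized by the congruences
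\begin{equation}\label{eq:oh}
\jac hN\tau_\zeta(M)\equiv\tau_M(\zeta)\pmod{(\zeta-1)^k},
\end{equation}
for every $k$ and all sufficiently large primes $N$ \cite{Oh}. Here $(\frac hN)$ is the Jacobi symbol. By \cite{Mu}, $h\,\tau_M(q)=1+6\lambda(M)(q-1)+\cdots$. When $h=1$, \emph{Habiro's invariant} $J_M$ belongs to $\widehat{\Z[q]}=\varprojlim\Z[q]/((q)_n)$ and satisfies $J_M(\zeta)=\tau_\zeta(M)$ and $J_M(-1)=1$. An element of $\widehat{\Z[q]}$ is determined by its values at the roots of unity of odd prime order \cite{Ha}.

\subsection*{Setting and statements}

A \emph{Markov section} of a combing $X$ is a finite disjoint union $R$ of squares $R_i=[-1,1]^2$, with coordinates $(x,y)$, that are positively transverse to $X$ and satisfy the following conditions.
\begin{enumerate}[(i)]
\item Every bounded orbit meets the interior of $R$.
\item The points of $R$ that return to $R$ form finitely many disjoint vertical strips $H_e\subset R_{i(e)}\cap\{|x|<1\}$. The first return map $f$ sends $H_e$ diffeomorphically onto a horizontal strip of $R_{j(e)}\cap\{|y|<1\}$, and vertical sides go to vertical sides.
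\item There are continuous fields of closed sectors $C^u\ni\partial_x$ and $C^s\ni\partial_y$ with $C^u\cap C^s=0$, and a metric, such that $Df$ sends $C^u$ into its interior and expands its vectors, and $Df^{-1}$ does the same for $C^s$.
\end{enumerate}
A \emph{Smale combing} is a combing that has a Markov section. This is the case when the bounded orbits form a hyperbolic set that contains no attractor and no repeller, see \cite{BB}.

A closed orbit $\gamma$ of a Smale combing is always run through once. It has a period $T(\gamma)$ and an unstable line field $E^u$. Set $\varepsilon(\gamma)=1$ if $E^u$ is orientable, $\varepsilon(\gamma)=-1$ otherwise, and
$$\tw(\gamma)=\tw(\gamma,E^u),\qquad \slk(\gamma)=\tw(\gamma)-\eu_X(\gamma,E^u).$$
When $X^\perp$ is trivial, $\slk(\gamma)$ is the linking number of $\gamma$ with its push-off along a trivialization. An \emph{orbit set} is a finite, possibly empty, sum $O=\sum k_\gamma\gamma$ with integers $k_\gamma\geqslant0$. Set $\varepsilon(O)=\prod\varepsilon(\gamma)^{k_\gamma}$, $T(O)=\sum k_\gamma T(\gamma)$ and
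$$\slk(O)=\sum_\gamma\bigl(k_\gamma\slk(\gamma)+k_\gamma(k_\gamma-1)\tw(\gamma)\bigr)+\sum_{\gamma\ne\gamma'}k_\gamma k_{\gamma'}\lk(\gamma,\gamma')\ \in\tfrac1h\Z,$$
where the last sum runs over ordered pairs. This is the self-linking number of the link made of $k_\gamma$ parallel strands in the unstable ribbon of each $\gamma$. Here is our main theorem.

\begin{theorem}\label{thm:main}
Let $X$ be a Smale combing of $\check M$. For every integer $k\geqslant0$, the series
$$\mathcal Z_k(s)=\sum_O\varepsilon(O)\,\slk(O)^k\,e^{-sT(O)}$$
converges for $\operatorname{Re}s$ large and extends meromorphically to a half-plane $\operatorname{Re}s>-\eta_k$ with $\eta_k>0$. The extension is holomorphic at $0$, and, with $q=e^\hbar$,
$$\sum_{k\geqslant0}\mathcal Z_k(0)\,\frac{\hbar^k}{k!}=\pm\,q^{p_1(X)/4}\,\tau_M(q).$$
If $h=1$, the sign is $(-1)^{p_1(X)/4}$.
\end{theorem}

The constant term is the torsion formula $\mathcal Z_0(0)=\pm1/h$. The next term shows that $\Theta$ is a regularized mean self-linking number. The theorem also has content in $\R^3$, where $\tau_M=1$. There, the linking numbers of the closed orbits give the Hopf invariant of the field and satisfy infinitely many universal identities.

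\begin{corollary}
For every Smale combing, $\mathcal Z_1(0)/\mathcal Z_0(0)=\Theta(M,X)$. If $\check M=\R^3$ and $H=p_1(X)/4$, then $\mathcal Z_k(0)=(-1)^HH^k$ for all $k$.
\end{corollary}

\begin{example}
Suppose that $R$ has one square and one strip, so that $X$ has a single closed orbit $\gamma$. The constructions of Section~\ref{sec:orbits} show that $M=\R P^3$, $\varepsilon(\gamma)=-1$, $\tw(\gamma)=0$ and $\slk(\gamma)=\pm\frac12$. The count is $(1+q^{\pm1/2}e^{-sT(\gamma)})^{-1}$. At $s=0$, it is the product of $q^{\mp1/4}$ and of the Ohtsuki series $(q^{1/4}+q^{-1/4})^{-1}$ of $\R P^3$.
\end{example}

To go beyond the expansion at $q=1$, we replace periods by lengths. The \emph{length} $|O|$ is the intersection number of $O$ with $R$. Let $\varepsilon_e=\pm1$ according as $f$ preserves or reverses the $x$-direction on $H_e$, let $\mathsf A_{ij}$ be the sum of the $\varepsilon_e$ with $(i(e),j(e))=(i,j)$, and set
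$$Z_X(q,t)=\sum_O\varepsilon(O)\,q^{\slk(O)}\,t^{|O|},\qquad\Delta(t)=\det(1-t\mathsf A).$$
The usual product formula for subshifts reads $Z_X(1,t)=1/\Delta(t)$, and we will see that $\Delta(1)=\pm h$.

\begin{theorem}\label{thm:wrt}
Let $X$ be a Smale combing of $\check M$. The sum of $\varepsilon(O)\zeta^{\slk(O)}t^{|O|}$ over the orbit sets whose multiplicities are all less than $N$ is a polynomial $P_\zeta(t)$. It satisfies $Z_X(\zeta,t)=P_\zeta(t)/\Delta(t^N)$ and
$$P_\zeta(1)=\jac hN\,h\;\zeta^{p_1(X)/4}\;\tau_\zeta(M).$$
\end{theorem}

\begin{theorem}\label{thm:habiro}
Assume in addition that $h=1$. Modulo any $(q)_n$, the series $Z_X(q,t)$ is the quotient of a polynomial in $t$ by a product of polynomials $\Delta(t^a)$. The values at $t=1$ of these fractions define an element of $\widehat{\Z[q]}$, and this element is
$$Z_X(q,1)=(-q)^{p_1(X)/4}\,J_M(q).$$
\end{theorem}

We do not claim an analogue of Theorem~\ref{thm:wrt} with true periods, and we do not treat flows with attractors. On the other hand, the hypothesis on $X$ is no topological restriction.

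\begin{proposition}\label{prop:exist}
Every combing of $\check M$ is homotopic to a Smale combing.
\end{proposition}

Section~\ref{sec:comb} proves Proposition~\ref{prop:exist} and extends the Gompf invariant to a quadratic function on a Heegaard diagram. Section~\ref{sec:quantum} expresses $\tau_\zeta(M)$ in terms of this function. Section~\ref{sec:orbits} turns that expression into a count of orbits and proves Theorems~\ref{thm:wrt} and~\ref{thm:habiro}. Section~\ref{sec:periods} contains the analytic continuation and ends with the proof of Theorem~\ref{thm:main}.

\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}

\section{More about combings}\label{sec:comb}

\subsection{Two computations of the Gompf invariant}

We use two results of \cite{Le1}, see also \cite[Theorems 1, 7 and 8]{Ma}. First, let $X$ and $Y$ be closed up combings such that the projection of $Y$ to $X^\perp$ is transverse to the zero section. Its zero set, cooriented by $X^\perp$, splits into the links $L_+$ and $L_-$ where $Y$ is a positive and a negative multiple of $X$, and
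\begin{equation}\label{eq:var}
p_1(Y)-p_1(X)=4\lk(L_+,L_-).
\end{equation}
Second, if $X$ and $Y$ define the same spin$^c$-structure, then $p_1(Y)-p_1(X)\in4\Z$, and this number vanishes only when $X$ and $Y$ are homotopic.

\begin{lemma}\label{lem:reverse}
Let $L$ be an oriented link with tubular coordinates $(x,y,t)$, where $(x,y)$ is defined up to sign, and assume that $X=\partial_t$ in the tube. Let $Y$ be equal to $X$ outside the open tube and to $-X$ on $L$. Assume that elsewhere the projection of $Y$ to $X^\perp$ is a positive multiple of $(x,-y)$. Then
$$p_1(Y)-p_1(X)=-4\bigl(\tw(L,\partial_x)+\eu_X(L,\partial_x)\bigr).$$
\end{lemma}
\begin{proof}
We may assume that the norm of the projection is a function of the radius that decreases near the boundary of the tube. Let $\nu$ be a small generic section of $X^\perp$ that is nonzero and constant on each meridian disk. Let $E$ be its zero set, and let $l$ be the linking number of $L$ with its push-off along $\nu$. Apply \eqref{eq:var} to $X$ and $Y+\nu$.

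Since $(x,-y)$ has degree $-1$, we get $L_-=-L$ up to a small isotopy, and $L_+=E+L'$. Here $L'$ is the parallel of $L$ in the direction obtained by reflecting $-\nu$ in the $x$-axis. Thus $\lk(L,L')=2\tw(L,\partial_x)-l$, while $\lk(L,E)=\eu_X(L,\nu)=\eu_X(L,\partial_x)+l-\tw(L,\partial_x)$.
\end{proof}

Let $L\subset\R^3$ be an oriented link with $d$ components whose horizontal projection is a diagram. The tangent, the horizontal normal and $\partial_z$ identify a neighborhood of each component with a standard tube, in a way that preserves $\partial_z$. Perform the surgery whose framings are the blackboard framings minus one. A \emph{surgery model} is a nowhere zero extension of $\partial_z$ to the solid torus that replaces the standard tube. Using the same model on all components gives a combing $X_L$. The model is \emph{normalized} if $p_1(X_L)=0$ for both orientations of a round circle.

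\begin{lemma}\label{lem:surgery}
Let $\Lambda$ be the linking matrix of the surgery, assumed to be invertible, and let $r\in\Z^d$ list the rotation numbers of the components of the diagram. For a normalized model,
$$p_1(X_L)=r^{T}\Lambda^{-1}r-3\sign(\Lambda)-2d.$$
\end{lemma}
\begin{proof}
We argue as for contact surgeries \cite{DGS}. Equip $\R^3\times[0,1]\subset\C^2$ with its constant complex structure. Extend it over each $2$-handle minus its center by one and the same almost complex structure, which induces the model on the new boundary. Gompf's definition $\theta_G=c_1^2-2\chi-3\sign$ gives $p_1(X_L)=c^T\Lambda^{-1}c-3\sign(\Lambda)+\kappa d$. Here $c_i$ is the relative Chern number of the $i$th handle, and $\kappa$ only depends on the model.

The frame of the $i$th tube turns $r_i$ times with respect to the constant frame. So $c_i=c_0+r_i$ up to an overall sign, where $c_0$ only depends on the model. The two round circles give $-(c_0\pm1)^2+3+\kappa=0$. Hence $c_0=0$ and $\kappa=-2$.
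\end{proof}

\subsection{Existence of Smale combings}

The following flows are smooth versions of the Reeb flows studied by R.~Avdek \cite{Av}.

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Present $M$ by a diagram $L$ as above, with straight orthogonal strands at the crossings. Thicken each component to a thin annulus transverse to $\partial_z$, with a longitudinal coordinate $t$ and a transverse coordinate $u$. Cut along the annuli and reglue by the Dehn twists $(t,u)\mapsto(t+\phi(u),u)$ that realize the surgery. Take $\phi$ constant near the boundary, and with a large constant slope except where its value is close to $0$ modulo the length of the component. The field $\partial_z$ descends to a combing $X_L$. This model is normalized, because the twist along a round circle is isotopic to the identity of the plane with compact support.

At each crossing, put a horizontal square between the two annuli. Its coordinates are the transverse coordinate $x$ of the upper annulus and the transverse coordinate $y$ of the lower one. Every bounded orbit meets these squares, and each branch of the return map has the form $(x,y)\mapsto(\pm\phi(x)\pm y+\mathrm{const},\pm x)$, on a strip where the slope of $\phi$ is large. So the squares form a Markov section.

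Adding two kinks of opposite signs that turn in the same direction changes one $r_i$ by $\pm2$ and preserves the framed link. Thus the Chern vector $r$ runs over all characteristic vectors of $\Lambda$, and $X_L$ runs over all spin$^c$-structures. Finally, add a distant unknot with framing $1$ and rotation number $1$ or $3$. This preserves $M$ and the spin$^c$-structure, and it changes $p_1$ by $-4$ or $4$, by Lemma~\ref{lem:surgery}.
\end{proof}

\subsection{The Gompf invariant as a quadratic function}

Consider a Morse function on $\check M$ that equals $z$ outside a compact set, with critical points $a_1,\dots,a_d$ of index $1$ below the level $0$ and $b_1,\dots,b_d$ of index $2$ above it. Let $V$ be a Morse--Smale gradient-like field, equal to $\partial_z$ outside a compact set, and linear with eigenvalues $\pm1$ near its zeros. The level $0$ is a surface $\Sigma$, cooriented by $V$. The ascending disk $\cA_i$ of $a_i$ and the descending disk $\cB_j$ of $b_j$ end on curves $\alpha_i$ and $\beta_j$ of $\Sigma$. We get a \emph{Heegaard diagram} $\cD$, pointed at $\infty$, which determines $V$ up to diffeomorphism and deformation.

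Orient the curves. Each crossing $c\in\alpha_i\cap\beta_j$ has a sign $\sigma(c)$ and lies on a flow line $\Gamma_c$ from $a_i$ to $b_j$. These lines form a graph $\Gamma$. Along $\Gamma_c$, the tangents to $\alpha_i$ and $\beta_j$, transported by the flow, give two transverse normal line fields $\ell_\alpha$ and $\ell_\beta$.

An integer valued function on the set of crossings is a \emph{cycle} if its sum on every curve is $0$, and a \emph{virtual matching} if its sum on every curve is $1$. A \emph{matching} is a nonnegative virtual matching. Matchings exist, since the intersection matrix has determinant $\pm h$. A cycle $\bz$ defines a $1$-cycle $L(\bz)=\sum\bz_c\Gamma_c$.

A matching $\bm$ defines a combing $X_\bm$ by Morse cancellation. Near each arc $\Gamma_c$ of $\bm$, choose coordinates in which $\Gamma_c=\{x=y=0,\ |z|\leqslant1\}$, $\cA_i\subset\{y=0\}$ and $\cB_j\subset\{x=0\}$. Interpolate linearly between $V$ and
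\begin{equation}\label{eq:model}
\bigl(x,\,-y,\,(z^2-1)/2\bigr)
\end{equation}
near the arc, and then increase the last component until it is positive on the axis. The homotopy class of $X_\bm$ does not depend on the choices, and $X_\bm$ is tangent to all the disks. Let $\ell\subset X_\bm^\perp$ be a line field on the union of the disks that is tangent to the $\cA_i$ and transverse to the $\cB_j$. Let $L(\bz)^{\pm\pm}$ be the four push-offs of $L(\bz)$ to a given side of the $\cA_i$ and a given side of the $\cB_j$. Set
$$\eu_\bm(\bz)=\eu_{X_\bm}(L(\bz),\ell),\qquad Q(\bz,\bz')=\frac14\sum_{\pm,\pm}\lk\bigl(L(\bz),L(\bz')^{\pm\pm}\bigr),\qquad Q(\bz)=Q(\bz,\bz).$$
The form $Q$ is symmetric.

A \emph{domain} is a rational combination $D$ of the bounded regions of the diagram. Its \emph{Euler measure} $\eu(D)$ is linear in $D$ and equals $\chi-k/4$ on a region with $k$ corners. Let $\bar D(c)$ be the mean of the four multiplicities of $D$ at $c$, and set $\bar D(\by)=\sum\by_c\bar D(c)$. Since $M$ is a rational homology sphere, for each cycle $\bz$ there is a unique domain $D_\bz$ such that the part of $\partial D_\bz$ on the $\alpha$-curves has boundary $\bz$. The domain $hD_\bz$ is integral.

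\begin{lemma}\label{lem:domain}
We have $Q(\bz,\bz')=\bar D_\bz(\bz')$ and $\eu_\bm(\bz)=\eu(D_\bz)+2\bar D_\bz(\bm)$.
\end{lemma}
\begin{proof}
The cycle $L(\bz)$ bounds the sum of $D_\bz$ and of a chain in the disks. The four push-offs of $\Gamma$ avoid the disks and cross $\Sigma$ in the four quadrants of each crossing. This gives the first formula.

It also shows that $\eu_\bm(\bz)$ is the Euler number of $X_\bm^\perp$ over $D_\bz$ relative to $\ell$. For $V^\perp=T\Sigma$, the corresponding number is $\eu(D_\bz)$. Take $\Sigma=\{z=0\}$ in \eqref{eq:model}. The cancellation is symmetric under $x\mapsto-x$ and $y\mapsto-y$, so it adds the same number $\delta$ in each of the $4d$ quadrants at the crossings of $\bm$. Over the whole of $\Sigma$, relative to infinity, the Euler numbers of $T\Sigma$ and $X_\bm^\perp$ are $-2d$ and $0$. Hence $\delta=\frac12$.
\end{proof}

\begin{proposition}\label{prop:gr}
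There is a function $\gr$ from virtual matchings to $\Z[1/2h]$ such that, for every matching $\bm$, every virtual matching $\by$ and every cycle $\bz$,
\begin{align}
\gr(\bm+\bz)&=\tfrac14p_1(X_\bm)-Q(\bz)-\eu_\bm(\bz),\label{eq:gr1}\\
\gr(\by+\bz)&=\gr(\by)-\eu(D_\bz)-\bar D_\bz(2\by+\bz).\label{eq:gr2}
\end{align}
The class of $\gr(\by)$ modulo $N$ only depends on the class of $\by$ modulo $N$.
\end{proposition}

On matchings, \eqref{eq:gr2} is R.~Lipshitz's index formula \cite{Lip}, and its relation to the Gompf invariant is known from \cite{HR}. We give a direct proof in order to fix the signs.

\begin{proof}
Define $\gr$ by \eqref{eq:gr1} for one matching $\bm$. Lemma~\ref{lem:domain} gives \eqref{eq:gr2}, which implies the last assertion. It remains to see that $\gr(\bm')=\frac14p_1(X_{\bm'})$ for any other matching $\bm'=\bm+\bz$.

Deform $V$ so that $L(\bz)$ is a smooth link. It has tubular coordinates $(x,y,t)$ in which the $\cA_i$ lie in $\{y=0\}$ and the $\cB_j$ lie in $\{x=0\}$. We may assume that $X_\bm$ and $X_{\bm'}$ agree outside the tube, and that their first two components are $(x,-y)$ inside it. Along $L(\bz)$, the third component is positive for $X_\bm$ and negative for $X_{\bm'}$. Up to homotopy, this is the situation of Lemma~\ref{lem:reverse}, with $\tw(L(\bz),\partial_x)=Q(\bz)$ and $\eu_{X_\bm}(L(\bz),\partial_x)=\eu_\bm(\bz)$.
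\end{proof}

We need one more description of $Q$. Let $\kappa$ assign a sign to each crossing. Build a surface $F_\kappa$ around $\Gamma$ from small disks of the $\cA_i$ and $\cB_j$ at the vertices, and from a band along each $\Gamma_c$. The band makes a quarter turn from $\ell_\alpha$ to $\ell_\beta$, which is right-handed or left-handed according to $\kappa(c)$. The twist of a link of $F_\kappa$, framed by the normal to $F_\kappa$, only depends on its homology class $\bz$. Call it $\tw_\kappa(\bz)$.

\begin{lemma}\label{lem:ribbon}
For every $\kappa$, $\tw_\kappa(\bz)+\tw_{-\kappa}(\bz)=2Q(\bz)$.
\end{lemma}
\begin{proof}
Changing $\kappa(c)$ inserts opposite half twists in $F_\kappa$ and $F_{-\kappa}$. They contribute $\pm\bz_c^2/2$, so the sum does not depend on $\kappa$. For a suitable $\kappa$, the two-sided push-offs of $L(\bz)$ from $F_\kappa$ and $F_{-\kappa}$ are $L(\bz)^{++}+L(\bz)^{--}$ and $L(\bz)^{+-}+L(\bz)^{-+}$.
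\end{proof}

\section{From the Gompf invariant to quantum invariants}\label{sec:quantum}

In this section $q=\zeta$ and $v=\zeta^{1/2}$, so that $[N-k]=-[k]$. The state sum below is modeled on G.~Kuperberg's invariant \cite{Ku} for the Borel part of quantum $\mathfrak{sl}_2$. The idea of comparing such a sum with the Hennings invariant on a diagram that comes from a surgery link is due to L.~Chang and S.~X.~Cui \cite{CC}. We need the exact exponents, so we do not rely on these two articles.

\subsection{A state sum}

A \emph{state} of $\cD$ is a function $\bx$ from the crossings to the nonnegative integers whose sum on every curve is $N-1$. Then $-\bx$ is congruent modulo $N$ to the virtual matching $N\bm-\bx$, so that $\gr(-\bx)$ is defined modulo $N$. Set
$$S(\cD)=([N-1]!)^d\sum_{\bx}\zeta^{-\gr(-\bx)}\prod_c\frac{\sigma(c)^{\bx_c}}{[\bx_c]!}.$$
Since $N-1$ is even, the orientations of the curves do not matter.

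\begin{lemma}\label{lem:inv}
The number $S(\cD)$ only depends on $M$.
\end{lemma}
\begin{proof}
By \cite[Proposition 7.1]{OS}, it suffices to consider three moves away from $\infty$: the creation of a bigon, a handleslide along an arc whose interior meets no curve, and a stabilization. In each case the old crossings remain. Extend a virtual matching by $0$ on the new crossings in the first two cases, and by $1$ in the third.

This extension preserves $\gr$. Indeed, the first two moves are realized by paths of vector fields along which the old edges of $\Gamma$, and the germs of the disks along them, vary continuously. So the three terms of \eqref{eq:gr1} are constant. In the third case, the cancellation undoes the birth of the new critical points. In particular, stabilizations preserve $S$. For the other two moves, we must show that the states that are nonzero on a new crossing cancel out.

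\emph{Bigon.} Fix the values on the old crossings. The two new crossings have opposite signs and carry $j$ and $k-j$, where $k\in[1,N-1]$ is fixed. Formula \eqref{eq:gr2}, applied to the bigon, shows that $\gr(-\bx)$ is an affine function of $j$ with slope $\pm(k-1)/2$. The sum is therefore a multiple of $\sum_j(-1)^jv^{\pm j(k-1)}\qb kj=0$.

\emph{Handleslide.} Say that $\alpha_1$ slides over $\alpha_2$. List the crossings $c_1,\dots,c_l$ of $\alpha_2$ in order, starting from the sliding arc. The new crossings $c'_a$ are parallel to them, and we may assume that $\sigma(c'_a)=\sigma(c_a)$. Fix the values on all other crossings and the sums $s_a=\bx_{c_a}+\bx_{c'_a}\leqslant N-1$, and let $k_a=\bx_{c'_a}$ vary. Then $k=\sum k_a\in[1,N-1]$ is fixed and $\sum s_a=N-1+k$.

Apply \eqref{eq:gr2} to the rectangle with corners $c_a,c'_a,c'_{a+1},c_{a+1}$. Moving one unit from $k_{a+1}$ to $k_a$ changes $\gr(-\bx)$ by $\pm(s_a+s_{a+1})/2$. The sign does not depend on $a$, since all these rectangles lie on the same side of $\alpha_2$. By the $q$-Vandermonde identity, the sum is a multiple of
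$$\sum_{k_1+\dots+k_l=k}v^{\pm\sum_{a<b}(k_as_b-k_bs_a)}\prod_a\qb{s_a}{k_a}=\qb{N-1+k}{k}=0.$$
The $\beta$-curves are treated in the same way.
\end{proof}

\subsection{Diagrams of surgery links}

The manifold $M$ is obtained by integral surgery on a closed pure braid \cite{Lic}. So it has a surgery diagram $L$, with blackboard framing and orthogonal crossings, in which the $i$th component consists of one overpass, from a point $p_i$ to a point $p'_i$, and one underpass. Framings can be adjusted by small kinks around $p'_i$. We arrange that the innermost kink at each $p'_i$ is negative. Let $\Lambda$ be the linking matrix.

Add to the plane a tube from $p_i$ to $p'_i$ for each $i$. Close up the underpass and the overpass by parallel arcs in the tube, to get $\alpha_i$ and $\beta_i$. This is a Heegaard diagram of $M$. Its handlebodies are the two half-spaces with the arcs of $L$ drilled out, and the surgery identifies the two tunnels of each component. Its crossings are those of $L$, and we may take for $\sigma(c)$ the usual sign in $L$.

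Let $\bx$ be a function on the crossings with the same sum on $\alpha_i$ and on $\beta_i$, for each $i$. A \emph{weight for $\bx$} is a rational valued function $w$ on the edges of the link diagram that decreases by $\bx_c$ when the strand passes over $c$, and increases by $\bx_c$ when it passes under $c$. Two weights for $\bx$ differ by a combination of the characteristic functions $1_i$ of the components. Let $w^+_c$ and $w^-_c$ be the means of the two values of $w$ on the upper and on the lower strand at $c$. With $\theta$ the angle of the tangent, set
$$\langle w,w\rangle=\sum_c\sigma(c)w^+_cw^-_c,\qquad\rot(w)=\frac1{2\pi}\int_Lw\,d\theta,\qquad\Phi(w)=\langle w,w\rangle+\rot(w).$$
The associated symmetric form satisfies $\langle1_i,1_j\rangle=\Lambda_{ij}$. So $\Phi$ has a unique critical point among the weights for $\bx$. The critical value $\Phi_*(\bx)$ is a quadratic polynomial in $\bx$ with coefficients in $\Z[1/2h]$.

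\begin{lemma}\label{lem:phi}
For every virtual matching, $\gr(\by)=-\Phi_*(-\by)-\frac34\sign(\Lambda)$.
\end{lemma}
\begin{proof}
Let $\bz$ be a cycle and let $D=D_\bz$. Along the link diagram, let $u$ be the multiplicity of $D$ on the left minus its multiplicity on the right, and let $\bar D$ be their mean. Then $u$ is a weight for $-\bz$. Because of the tubes, $\bar D$ has the same value $\nu_i$ at $p_i$ and $p'_i$. The Gauss--Bonnet formula in the plane gives $\rot(u)=\eu(D)+2\sum\nu_i$.

At a crossing $c$, the function $\bar D$ jumps by $-\sigma(c)u^-_c$ along the upper strand and by $\sigma(c)u^+_c$ along the lower strand. On both strands, its mean is $\bar D(c)$. Let $w$ be a weight for $-\by'$, where $\by'$ has sum $\lambda_i$ on $\alpha_i$ and $\beta_i$. Summation by parts along the overpasses and the underpasses gives
$$\langle w,u\rangle=\bar D(\by')-\sum_i\lambda_i\nu_i.$$
In particular, $\langle1_i,u\rangle=0$ and $\langle u,u\rangle=\bar D(\bz)$. So, if $w$ is the critical weight for $-\by$, then $w+u$ is the critical weight for $-\by-\bz$, and
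$$\Phi(w+u)-\Phi(w)=2\bar D(\by)+\bar D(\bz)+\eu(D).$$
By \eqref{eq:gr2}, the two sides of the statement differ by a constant.

Evaluate them on the matching $\bm$ made of the innermost kinks. Let $L'$ be the diagram without these kinks, and let $r$ list its rotation numbers. A weight for $-\bm$ equals $k_i+1$ on the loop of the $i$th kink, which makes $\frac34$ of a positive turn, and $k_i$ on the rest of the component. Hence $\Phi=k^T\Lambda k+r^Tk+d/2$ and $\Phi_*(-\bm)=-\frac14r^T\Lambda^{-1}r+d/2$.

On the other hand, we can take $V=\partial_z$ outside a neighborhood of $L$, where $\cA_i$ and $\cB_i$ are the vertical walls between the link and the plane. Inside, we can copy on every component the field chosen for a diagram without crossings. The cancellations take place near the kinks. So $X_\bm=X_{L'}$ for a fixed surgery model. This model is normalized: when $L'$ is a round circle, the Heegaard diagram is a stabilization of the empty one. Lemma~\ref{lem:surgery} now shows that the constant is zero.
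\end{proof}

\subsection{Comparison with the Hennings invariant}

The small quantum group has generators $E,F,K$, with $E^N=F^N=0$, $K^N=1$, $KE=\zeta EK$, $KF=\zeta^{-1}FK$ and $[E,F]=(K-K^{-1})/(v-v^{-1})$. For $w\in\Z/N$, let $\pi_w$ be the idempotent on which $K=\zeta^w$. The $R$-matrix and its inverse are
\begin{align*}
\mathcal R&=\Bigl(\sum_{w,w'}\zeta^{ww'}\pi_w\otimes\pi_{w'}\Bigr)\sum_{n<N}v^{n(n-1)/2}\frac{(v-v^{-1})^n}{[n]!}F^n\otimes E^n,\\
\mathcal R^{-1}&=\sum_{n<N}v^{-n(n-1)/2}\frac{(v^{-1}-v)^n}{[n]!}F^n\otimes E^n\Bigl(\sum_{w,w'}\zeta^{-ww'}\pi_w\otimes\pi_{w'}\Bigr).
\end{align*}
Up to a scalar, the symmetrized integral is the trace $\mu$ with $\mu(E^aF^b\pi_w)=\delta_{a,N-1}\delta_{b,N-1}$.

Draw $L$ so that both strands point upwards at each crossing. Put $\mathcal R^{\sigma(c)}$ at $c$, with its first factor on the upper strand, and put $K^\rho$ on each edge that makes $\rho$ positive turns. Multiply along each component, from right to left, and apply $\mu$. This gives a number $\langle L\rangle$. If $\Lambda$ has $d_+$ positive and $d_-$ negative eigenvalues, and if $U_\pm$ is the $\pm1$-framed unknot, the theorem of Chen, Kuppum and Srinivasan \cite[Theorem 1.1]{CKS} on the Hennings invariant states that
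\begin{equation}\label{eq:cks}
\langle L\rangle\,\langle U_+\rangle^{-d_+}\langle U_-\rangle^{-d_-}=h\,\tau_\zeta(M).
\end{equation}
The opposite convention for the braiding reverses the orientation of $M$ on both sides, so it does not affect this statement.

\begin{proposition}\label{prop:S}
For every Heegaard diagram of $M$, $S(\cD)=(\frac hN)\,h\,\tau_\zeta(M)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:inv}, we may use the diagram of $L$. On each component, all the $F$'s come before all the $E$'s. So the nonzero terms of $\langle L\rangle$ are indexed by a state $\bx$ and an integral weight $w$ for $\bx$, taken modulo $N$. With $n=\bx_c$, the crossing $c$ contributes
$$\frac{\sigma(c)^n(v-v^{-1})^n}{[n]!}\ \zeta^{\,\sigma(c)(w_c^+w_c^--n/4)\,+\,n(w_c^+-w_c^-)/2}.$$
The last term of the exponent is the sum of $(w_{\rm in}^2-w_{\rm out}^2)/4$ over the two strands, so these terms cancel along $L$. Tilting the two strands by an eighth of a turn each, to make them orthogonal, changes $\rot(w)$ by $-\sigma(c)n/4$. Hence the total exponent, including the powers of $K$, is $\Phi(w)$.

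Put $G(\Lambda)=\sum_{k\in(\Z/N)^d}\zeta^{k^T\Lambda k}$ and $C=(v-v^{-1})^{N-1}$. Completing the square gives
$$\langle L\rangle=C^d\,G(\Lambda)\sum_\bx\zeta^{\Phi_*(\bx)}\prod_c\frac{\sigma(c)^{\bx_c}}{[\bx_c]!}.$$
For the figure-eight curve with one crossing of sign $\pm$, we have $\Phi_*(n)=\pm3n/4$. Thus $\langle U_\pm\rangle=C\,G(\pm1)\,\zeta^{\mp3/4}/[N-1]!$. Diagonalizing $\Lambda$ modulo $N$ gives $G(\Lambda)=(\frac{\det\Lambda}N)G(1)^d=(\frac hN)G(1)^{d_+}G(-1)^{d_-}$. By Lemma~\ref{lem:phi}, the left-hand side of \eqref{eq:cks} is therefore $(\frac hN)S(\cD)$.
\end{proof}

\section{From Heegaard diagrams to closed orbits}\label{sec:orbits}

From now on, $X$ is a combing with a Markov section $R$. We regard each index $e$ as an edge from $i(e)$ to $j(e)$.

\subsection{The diagram of a Markov section}

\begin{proposition}\label{prop:plug}
There is a Heegaard diagram of $M$, with two curves $\alpha_i$ and $\beta_i$ for each square, whose crossings are one point $m_i\in\alpha_i\cap\beta_i$ of sign $-1$ for each $i$, and one point $e\in\alpha_{i(e)}\cap\beta_{j(e)}$ of sign $\varepsilon_e$ for each edge. For $\bm=\sum m_i$, the combing $X_\bm$ is homotopic to $X$. In particular, $\Delta(1)=\pm h$.
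\end{proposition}
\begin{proof}
Choose $\eta<1$ such that $H_e\subset\{|x|<\eta\}$ and $f(H_e)\subset\{|y|<\eta\}$ for all $e$. Thicken each $R_i$ to a thin flow box $R_i\times[-2,2]$, in which $X=\partial_z$ after a time change. In the box, replace $X$ by $V=(\chi x,-\chi y,g)$, where:
\begin{itemize}
\item the functions $\chi\geqslant0$ and $g-1$ are supported in the interior, and $\chi>0$ wherever $g\ne1$;
\item $g<0$ on the square $\{|x|,|y|\leqslant\eta,\ z=0\}$, and $g>0$ on the axis for $|z|>1$;
\item $V$ is given by \eqref{eq:model} near the segment $|z|\leqslant1$ of the axis.
\end{itemize}
The zeros are $a_i=(0,0,1)$ and $b_i=(0,0,-1)$. Along an orbit in the box, $|x|$ does not decrease and $|y|$ does not increase. Off the axis, they can both be constant only where $g=1$. So an orbit that stays in the box for all positive times, or for all negative times, tends to a zero.

An orbit that enters with $|y|<\eta$ can only cross $\{z=0\}$ where $|x|>\eta$. So it tends to $b_i$ if $x=0$, and otherwise it leaves with $|x|>\eta$. In the second case it never meets a box again, and it goes to infinity by condition (i). The two unstable separatrices of $b_i$ escape in the same way. Symmetrically, an orbit that leaves with $|x|<\eta$ comes from $a_i$ if $y=0$, and from infinity otherwise, and the stable separatrices of $a_i$ come from infinity.

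Thus every orbit of $V$ goes from a zero or from infinity to a zero or to infinity. The orbits that join two zeros are the segments of the axes and, for each $e$, the orbit through the point of $H_e\cap\{y=0\}\cap f^{-1}\{x=0\}$. They are transverse intersections, by (iii). By \cite{Sm}, $V$ is gradient-like for a Morse function as in Section~\ref{sec:comb}. Coorienting $\cA_i$ by $\partial_y$ and $\cB_i$ by $\partial_x$ gives the stated signs, so the intersection matrix is $\mathsf A-1$. Finally, $X_\bm$ is obtained by making $g$ positive on the axes, and the linear homotopy from $X_\bm$ to $\partial_z$ has no zero.
\end{proof}

A \emph{circulation} is a family $n=(n_e)$ of nonnegative integers such that, at each vertex $i$, the sums over the incoming and over the outgoing edges have the same value $n_i$. Write $|n|=\sum n_e$ and $\varepsilon^n=\prod\varepsilon_e^{n_e}$. A circulation defines the cycle $\bz(n)=\sum n_ee-\sum n_im_i$. An orbit set $O$ defines a circulation $n$, with $|O|=|n|$ and $\varepsilon(O)=\varepsilon^n$. Moreover,
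\begin{equation}\label{eq:euO}
\sum_\gamma k_\gamma\eu_X(\gamma,E^u)=\eu_\bm(\bz(n)).
\end{equation}
Indeed, $O$ is homologous to $L(\bz(n))$ in the union of the boxes and of the flow tubes of the strips. There $E^u$ extends, up to homotopy, to a line field that lies in $C^u$ and equals $\partial_x$ in the boxes. The homotopy from $X$ to $X_\bm$ stays tangent to $\{x=0\}$ and $\{y=0\}$, and it carries this line field to $\ell$ along $\Gamma$.

\subsection{Self-linking numbers on the template}

Collapsing the $y$-direction gives the template of Birman and Williams \cite{BW}. It has a branch segment $I_i=[-1,1]$ for each square. It has a band for each edge, which goes from a subinterval $I_e$ of the interior of $I_{i(e)}$ onto $I_{j(e)}$. We still write $f:I_e\to I_{j(e)}$ for the corresponding affine map. Any finite family of closed orbits, with their unstable ribbons, is isotopic to the corresponding family of periodic orbits of the template, with the ribbons given by the template.

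A \emph{shuffle} of a circulation $n$ is a family of words $\omega=(\omega_j)$, where $\omega_j$ contains $n_e$ times each letter $e$ with $j(e)=j$. It defines a link in the template: draw $n_e$ parallel strands in the band $e$, and let the strands reach $I_j$ in the order given by $\omega_j$. Each component of this link follows a multiple of a closed orbit. So a shuffle defines an orbit set. If the edges that end at each vertex are ordered, $\inv(\omega)$ denotes the total number of inversions in the words $\omega_j$.

\begin{lemma}\label{lem:shuffle}
This construction is a bijection from the shuffles of $n$ to the orbit sets with circulation $n$. For suitable orders, $\slk(O)=P(n)+\inv(\omega)$, where
$$P(n)=Q(\bz(n))-\eu_\bm(\bz(n))-\frac14\Bigl(\sum_in_i^2-\sum_en_e^2\Bigr).$$
\end{lemma}
\begin{proof}
The bijection is a signed form of that of Gessel and Reutenauer \cite{GR}. An orbit set comes from the link made of $k_\gamma$ parallel strands in the ribbon of each $\gamma$. Conversely, take two points of a link on the same branch segment. If their forward itineraries differ, these itineraries determine their order, because the strands of a band do not cross. If the itineraries agree, the two points have the same incoming edge, by periodicity. So the orbit set determines the shuffle.

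Let $K_\omega$ be the link of $\omega$, framed by the template. By \eqref{eq:euO}, $\slk(O)=\tw(K_\omega)-\eu_\bm(\bz(n))$. Exchanging two distinct adjacent letters inserts one crossing in $K_\omega$, whose sign is given by the relative position of the two bands in the $y$-direction. So, if the edges are ordered by $y$ or by $-y$, then $\tw(K_\omega)=\tw(K_0)+\inv(\omega)$, where $K_0$ is the link of the increasing words. For the link $K_1$ of the decreasing words, $\tw(K_1)-\tw(K_0)=\frac12(\sum n_i^2-\sum n_e^2)$.

It remains to prove that $\tw(K_0)+\tw(K_1)=2Q(\bz(n))$. The links $K_0$ and $K_1$ lie on the two surfaces obtained by narrowing the bands so that they reach each $I_j$ side by side, in increasing or in decreasing order. In such a surface, rotate a disk around $I_j$ by a quarter turn about the $z$-axis, so that it lies in $\{x=0\}$ with the incoming bands in their $y$-order. It becomes the disk of $\cB_j$ around $b_j$. The incoming bands get a quarter twist, and the band along $\Gamma_{m_j}$ gets the opposite one. The rotations for the two surfaces are opposite. So these surfaces are $F_\kappa$ and $F_{-\kappa}$ for some $\kappa$, and Lemma~\ref{lem:ribbon} applies.
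\end{proof}

MacMahon's formula for the inversions of words now gives
\begin{equation}\label{eq:Z}
Z_X(q,t)=\sum_n\varepsilon^nq^{P(n)}\frac{\prod_i(q)_{n_i}}{\prod_e(q)_{n_e}}\,t^{|n|}
=\sum_n\varepsilon^nq^{Q(\bz(n))-\eu_\bm(\bz(n))}\frac{\prod_i[n_i]!}{\prod_e[n_e]!}\,t^{|n|}.
\end{equation}

\subsection{Proofs of Theorems~\ref{thm:wrt} and~\ref{thm:habiro}}

\begin{proof}[Proof of Theorem~\ref{thm:wrt}]
Let $P_\zeta(t)$ be the part of the last sum of \eqref{eq:Z} where all the $n_i$ are less than $N$, evaluated at $q=\zeta$. It is a polynomial.

Write $n_e=Nk_e+b_e$ with $0\leqslant b_e<N$. By the $q$-Lucas theorem, the term of $n$ vanishes at $\zeta$ unless the incoming sum of $b$ at each vertex is less than $N$. In that case each outgoing sum of $b$ is at least the incoming sum, to which it is congruent. The totals agree, so $b$ and $k$ are circulations. The same theorem then writes the term of $n$ as the product of the term of $b$ in $P_\zeta(t)$ and the term of $k$ in $Z_X(1,t^N)$. Hence $Z_X(\zeta,t)=P_\zeta(t)/\Delta(t^N)$.

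On the other hand, $\slk(O+N\gamma)\equiv\slk(O)$ modulo $N$. So $Z_X(\zeta,t)$ is also the product of the sum in the statement and of $\prod_\gamma(1-\varepsilon(\gamma)t^{N|\gamma|})^{-1}=1/\Delta(t^N)$. That sum is therefore $P_\zeta(t)$.

The states of the diagram of Proposition~\ref{prop:plug} are the $\bx=(N-1)\bm+\bz(n)$, where $n$ is a circulation with all $n_i<N$. By \eqref{eq:gr1},
$$-\gr(-\bx)\equiv-\gr(\bm-\bz(n))=Q(\bz(n))-\eu_\bm(\bz(n))-\tfrac14p_1(X).$$
Moreover, $(-1)^{N-1-n_i}[N-1]!/[N-1-n_i]!=[n_i]!$. Thus $S(\cD)=\zeta^{-p_1(X)/4}P_\zeta(1)$, and Proposition~\ref{prop:S} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $\xi$ be a root of unity of any order $a\geqslant1$, and assume that $\xi=1$ or $h=1$. The coefficients of $Z_X(\xi e^\hbar,t)$, as a series in $\hbar$, belong to $\C[t,\Delta(t^a)^{-1}]$.
\end{lemma}
\begin{proof}
Fix residues $b_e\in[0,a-1]$, and consider the circulations $n=ak+b$. There are constants $b_i\in[0,a-1]$ and $c_i,c'_i\geqslant0$ such that $n_i=ak_i+b_i$, and such that the circulation condition reads
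$$k_i=c_i+\sum_{j(e)=i}k_e=c'_i+\sum_{i(e)=i}k_e.$$

We claim that $\varepsilon^n\xi^{P(n)}$ is a constant multiple of $\varepsilon^k$. This is clear if $\xi=1$, so let $h=1$. Then $P$ takes integral values. For a circulation $g$, its quadratic part $P_2(g)$ is the twist of the link $K_0$ of $g$, so that $(-1)^{2P_2(g)}=\varepsilon^g$. Since
$$P(n+ag)-P(n)=a\bigl(P(n+g)-P(n)\bigr)+a(a-1)P_2(g)$$
and $\xi^{a(a-1)/2}=(-1)^{a-1}$, adding $ag$ to $n$ multiplies $\varepsilon^n\xi^{P(n)}$ by $\varepsilon^g$. Any two of our circulations become equal after such additions, and the claim follows.

Next, take logarithms of the factors of $(q)_{al+b}$ at $q=\xi e^\hbar$, and sum them over arithmetic progressions. This shows that $(q)_{al+b}$ is the product of $(-a^2\hbar)^l\,l!$ and of a series in $\hbar$ whose coefficients are polynomials in $l$, with constant term $(\xi)_b\ne0$. Also, $\sum k_i-\sum k_e=\sum c_i$ is constant. So each coefficient in the statement is a finite sum of series $t^{\sum b_e}\sum_k\pi(k)\prod_ik_i!\prod_ey_e^{k_e}/k_e!$, where $\pi$ is a polynomial and $y_e=\varepsilon_et^a$.

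When $\pi=1$, the sum over $k$ is the expectation of
$$\prod_iw_i^{c_i}\bar w_i^{c'_i}\ \exp\sum_ey_e\bar w_{i(e)}w_{j(e)}$$
for independent standard complex Gaussian variables $w_i$. By Wick's formula, it is a polynomial in $y$ divided by a power of $\det(1-Y)$, where $Y$ is the matrix of the form in the exponential. The general case follows by applying the operators $y_e\,\partial/\partial y_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:habiro}]
The ring $\Z[q]/((q)_n)$ embeds in a finite product of rings $\C[q]/(q-\xi)^k$. By Lemma~\ref{lem:rational}, multiplying $Z_X$ by a suitable product of polynomials $\Delta(t^a)$ gives a polynomial in $t$ over this ring. Since $\Delta(1)=\pm1$, the value at $t=1$ lies in the ring, and these values are compatible when $n$ varies.

Here $p_1(X)\in4\Z$, by Lemma~\ref{lem:surgery} and the congruence $r^T\Lambda^{-1}r\equiv\sign(\Lambda)\pmod8$. By Theorem~\ref{thm:wrt}, $Z_X(q,1)$ and $\Delta(1)\,q^{p_1(X)/4}J_M(q)$ agree at all roots of unity of odd order $N>1$. So they are equal.

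To find the sign, take $q=-1$. Each $\slk(\gamma)$ is odd, as for any knot framed by a parallelization whose first vector is tangent to it. So $Z_X(-1,t)$ is the product over $\gamma$ of the factors $(1-\varepsilon(\gamma)t^{|\gamma|})/(1-\varepsilon(\gamma)t^{2|\gamma|})$, that is, $\Delta(t)/\Delta(t^2)$. Thus $Z_X(-1,1)=1=J_M(-1)$, and $\Delta(1)=(-1)^{p_1(X)/4}$.
\end{proof}

For every $h$, Lemma~\ref{lem:rational} defines $Z_X(e^\hbar,1)$ as a series in $\hbar$.

\begin{proposition}\label{prop:oh}
With $q=e^\hbar$, we have $Z_X(q,1)=\frac h{\Delta(1)}\,q^{p_1(X)/4}\,\tau_M(q)$.
\end{proposition}
\begin{proof}
Fix $k$ and a large prime $N$, and put $r=q^{1/h}$. The ring $\Z[r]/((r-1)^{k-1}(r^N-1))$ embeds in $\Q[r]/(r-1)^k\times\Q(\zeta)$. By Lemma~\ref{lem:rational} and Theorem~\ref{thm:wrt}, $\Delta(t)^l\Delta(t^N)Z_X$ is a polynomial in $t$ over this ring, for some $l$. Setting $t=1$, we get an element of $\Z[1/h][r]$ that equals $Z_X(q,1)$ modulo $(r-1)^k$, and whose value at $r=\zeta^{1/h}$ is
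$$Z_X(\zeta,1)=\frac h{\Delta(1)}\,\zeta^{p_1(X)/4}\jac hN\tau_\zeta(M).$$
Modulo $(\zeta-1)^k$, fractional powers of $\zeta$ are given by their binomial series. So $\frac{\Delta(1)}hq^{-p_1(X)/4}Z_X(q,1)$ satisfies the congruences \eqref{eq:oh}.
\end{proof}

\section{From lengths to periods}\label{sec:periods}

We approximate the return time by locally constant functions. All the resulting series have the same value at $s=0$, and the point is to bound them uniformly. For this, we adapt the weighted kneading matrices of Baladi and Ruelle \cite{BR} to a noncommutative algebra.

\subsection{Periods as sums over paths}

\begin{lemma}\label{lem:psi}
There are real numbers $\Psi(w)$, indexed by the nonempty edge paths, and constants $C$ and $\theta<1$, such that $\sum_{|w|=n}|\Psi(w)|\leqslant C\theta^n$ and
$$T(\gamma)=\sum_{p\in\gamma\cap R}\ \sum_{w}\Psi(w)$$
for every closed orbit, where $w$ runs over the initial segments of the itinerary of $p$. Furthermore, the sum of $\Psi$ over all occurrences of subpaths in a path $w$ lies between $|w|/C$ and $C|w|$.
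\end{lemma}
\begin{proof}
Let $w$ be a path of length $n$. For $(y,x)\in[-1,1]^2$, there is a unique orbit segment $p_0,\dots,p_n$ of $f$ that follows $w$, with $p_0$ at height $y$ and $p_n$ at abscissa $x$. Let $T_w(y,x)$ be its duration, and let $T_w=T_w(0,0)$. Define $\Psi$ by requiring that $T_w$ be the sum of $\Psi$ over the occurrences of subpaths in $w$. The last assertion is then clear. If $w$ is the cycle of $\gamma$, then $T_{w^k}/k\to T(\gamma)$, so the formula for $T(\gamma)$ will follow from the estimate.

Let $b(w)$ be the maximum of $|\xi|/|Df^n\xi|$ for $\xi\in C^u$ at the points that follow $w$. Define $a(w)$ in the same way with $f^{-1}$ and $C^s$. By bounded distortion, $b(w)$ is comparable to the length of the arc of $\{y=0\}$ that follows $w$. A definite proportion of this arc is sent by $f^n$ near the vertical sides, outside all the strips. So the total length of these arcs decays exponentially. The same holds for $a$, and
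$$\sum_{|w|=n}\bigl(a(w)+b(w)\bigr)\leqslant C\theta_0^n,\qquad\theta_0<1.$$

Write $w=w'_kw''_k$ with $|w'_k|=k$, and set $\delta(w)=\max_{0\leqslant k\leqslant n}a(w'_k)b(w''_k)$. We have $|\partial_yp_k|\leqslant Ca(w'_k)$ and $|\partial_xp_k|\leqslant Cb(w''_k)$. In particular, the functions $T_w$ are uniformly Lipschitz. The vectors $\xi_k=\partial_x\partial_yp_k$ satisfy $\xi_{k+1}=Df\,\xi_k+O(\delta(w))$, where $\xi_0$ is horizontal and $\xi_n$ is vertical. Split $\xi_k$ along the lines spanned by $\partial_yp_k$ and $\partial_xp_k$. The first component vanishes for $k=0$ and is contracted forwards. The second vanishes for $k=n$ and is contracted backwards. Hence $\xi_k=O(\delta(w))$ and $\partial_x\partial_yT_w=O(n\,\delta(w))$.

Now $\Psi(ewe')=T_{ewe'}-T_{ew}-T_{we'}+T_w$. The orbit segments of $ewe'$ and $ew$ start on the same horizontal curve and both follow $w$. So they are $O(b(w))$-close along $e$. Likewise, those of $ewe'$ and $we'$ are $O(a(w))$-close along $e'$. Up to $O(\delta(w))$, the number $\Psi(ewe')$ is thus a mixed difference $T_w(y,x)-T_w(y,0)-T_w(0,x)+T_w(0,0)$. It is therefore $O(n\,\delta(w))$, and $\sum_{|w|=n}\delta(w)=O(n\theta_0^n)$.
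\end{proof}

\subsection{A trace formula}

Let $I_w$ be the interval of the points of the branch segments that follow the path $w$. Fix a large integer $D$. Let $\mathcal P$ be the set of endpoints of the $I_w$ with $0\leqslant|w|\leqslant D$. The \emph{depth} $|p|$ of such an endpoint is $|w|$, and $f$ lowers positive depths by one. The points of $\mathcal P$ cut the branch segments into open \emph{cells}. The function
$$g(x)=\exp\Bigl(-s\sum_{1\leqslant|w|\leqslant D,\ x\in I_w}\Psi(w)\Bigr)$$
is constant on each cell. Let $g(O)$ be its product over the points of $O$ on the branch segments, with multiplicities.

Let $W$ be the space spanned by the characteristic functions $E_J$ of the cells. For $\varphi\in W$, let $L_e\varphi\in W$ be the function $\varepsilon_e\,(g\varphi)\circ(f|_{I_e})^{-1}$ on $I_{j(e)}$, and set $L=\sum L_e$.

With $q=e^\hbar$, let $\cF_i$ be the $\C[[\hbar]]$-algebra generated by the $E_J$ with $J\subset I_i$, subject to $E_{J'}E_J=qE_JE_{J'}$ for $J<J'$. Set $\cF=\bigotimes\cF_i$. On the subalgebra generated by the cells of $I_e$, the map $L_e$ extends to a morphism to $\cF_{j(e)}$ if $\varepsilon_e=1$, and to an antimorphism if $\varepsilon_e=-1$. Extend $P$ to a quadratic polynomial, without constant term, in all the variables $n_e$.

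\begin{definition}
The linear map $\cL:\cF\to\cF$ is defined on increasing monomials in the $E_J$ as follows. It vanishes if some cell lies outside the $I_e$. Otherwise, split the monomial into its parts in the $I_e$, of degrees $n_e$. Apply the $L_e$ to these parts, multiply the results in each $\cF_j$ in the order of Lemma~\ref{lem:shuffle}, and multiply by $q^{P(n)}$.
\end{definition}

\begin{lemma}\label{lem:trace}
We have $\Tr(t^{\deg}\cL)=\sum_O\varepsilon(O)\,q^{\slk(O)}g(O)\,t^{|O|}$.
\end{lemma}
\begin{proof}
Use the basis of increasing products of the divided powers $E_J^n(1-q)^n/(q)_n$. By the $q$-binomial theorem, $L_e$ distributes the strands of a cell $J$ among the cells of $f(J)$ in all possible ways, without any power of $q$. The product in $\cF_j$ then sums $q^{\inv}$ over the words that are compatible with the order of the cells. So the trace is a sum over the shuffles $\omega$, together with a nondecreasing assignment of cells to the points of $K_\omega$ on the branch segments, such that each cell lies in the image of the previous one.

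Since $f$ is expanding and no point of $\mathcal P$ is periodic, there is exactly one such assignment. It is given by the cells of the actual periodic points. Conclude with Lemma~\ref{lem:shuffle}.
\end{proof}

For $p\in\mathcal P\cap I_i$ with $p\ne-1$, let $u_p$ be the characteristic function of $[-1,p]\subset I_i$. These functions form a basis of $W$. For an operator $B$ of $W$, let $B(p,p')$ be the coefficient of $u_{p'}$ in $Bu_p$. Order the branch segments, and hence $\mathcal P$. The increasing monomials in the $u_p$ form a basis of $\cF$, since they do so modulo $\hbar$. We use this basis to identify $\cF$ with $\Sym(W)[[\hbar]]$, degree by degree.

\begin{lemma}\label{lem:structure}
For $p_1\leqslant\dots\leqslant p_n$, the coefficient of $\hbar^k$ in $\cL(u_{p_1}\cdots u_{p_n})$ is
$$\sum_{U\subset\{1,\dots,n\},\ |U|\leqslant2k}K_{k,|U|}\Bigl(\prod_{a\in U}u_{p_a}\Bigr)\prod_{a\notin U}Lu_{p_a},$$
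where $K_{k,r}$ is an endomorphism of $\Sym^rW$ of the form
$$K_{k,r}(u_{p_1}\cdots u_{p_r})=\sum_{(e_a),\,(p'_a),\,\phi}\kappa\ \prod_{a=1}^rL_{e_a}(p_a,p'_a)\,u_{p'_{\phi(a)}}.$$
Here $\phi$ runs over the maps from $\{1,\dots,r\}$ to itself, and the coefficients $\kappa$ are bounded independently of the indices, of $D$ and of $s$.
\end{lemma}
\begin{proof}
Split each $u_{p_a}$ into its restrictions to the $I_e$. Restrictions to different intervals commute up to a power of $q$. So $\cL(u_{p_1}\cdots u_{p_n})$ is a sum, over the edges $e_1,\dots,e_n$, of a power of $q$ times a product in $\cF$ of the $L_{e_a}u_{p_a}$. The exponent is a sum of terms that depend on one $e_a$, or on one pair $(e_a,e_b)$ with $a<b$. The relative order of two factors in the product also only depends on this pair.

It remains to straighten a product of elements $u_{p'_a}$. For $p<p'$ on the same segment, $u_{p'}u_p=q\,u_pu_{p'}+(1-q)u_p^2$. Let $N_p$ count the factors $u_p$ of an increasing monomial, and let $N_{<p}$ count its factors to the left of $p$ on the same segment. Left multiplication by $u_{p'}$ is then the operator
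$$u_{p'}\,q^{N_{<p'}}+\sum_{p<p'}u_p\,q^{N_{<p}}(1-q^{N_p})$$
of $\Sym(W)[[\hbar]]$, where $p$ runs over the segment of $p'$. Its coefficient of $\hbar^j$ is a sum over the choices of $j$ factors that are already present. Each choice creates a new factor, at $p'$ or at the position of a chosen factor, with a bounded coefficient that only depends on the relative order of these positions.

Thus each power of $\hbar$, in the exponent or in the straightening, involves at most two indices. Group the terms according to the set $U$ of the indices involved. The contribution of $U$ does not depend on the other indices, and each of those contributes $Lu_{p_a}$.
\end{proof}

Let $\mathcal Z_k^D(s,t)$ be the coefficient of $\hbar^k/k!$ in the series of Lemma~\ref{lem:trace}. Lemma~\ref{lem:structure} gives
\begin{equation}\label{eq:wick}
\mathcal Z^D_k(s,t)=\frac{k!}{\det(1-tL)}\sum_{r=0}^{2k}t^r\Tr\Bigl(\Sym^r\bigl((1-tL)^{-1}\bigr)\circ K_{k,r}\Bigr).
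\end{equation}
Indeed, for fixed endomorphisms $K_{k,r}$, it suffices to check this identity for a diagonalizable $L$. In an eigenbasis, it reduces to $\sum_n\binom nr\lambda^{n-r}=(1-\lambda)^{-r-1}$.

\subsection{Proof of Theorem~\ref{thm:main}}

Set $\Delta_D(s)=\det(1-L)$ and $F_{k,D}(s)=\Delta_D(s)^{2k+1}\mathcal Z^D_k(s,1)$. By \eqref{eq:wick}, these are entire functions of $s$.

\begin{lemma}\label{lem:bound}
For every $k$, there is an $\eta>0$ such that $\Delta_D$ and $F_{k,D}$ are bounded on each compact subset of $\{\operatorname{Re}s>-\eta\}$, uniformly for large $D$.
\end{lemma}
\begin{proof}
The constants below do not depend on $D$, and products of operators are written as products of the matrices $B(p,p')$. The coordinates of a function in the basis $(u_p)$ are its downward jumps. Inside $I_e$, the function $gu_p$ jumps at $p$, and by $O(|\Psi(w)|)$ at the other endpoints of the intervals $I_w$. The ends of $I_e$ are sent to points of depth $0$. So $L_e=S_e+T_e$, where $S_e(p,p')$ vanishes unless $p$ is interior to $I_e$ and $p'=f(p)$, in which case it is the left limit of $g$ at $p$, and where
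$$|T_e(p,p')|\leqslant\delta(p'),\qquad\sum_{|p'|=n}\delta(p')\leqslant C\theta^n.$$

Set $S=\sum S_e$ and $T=\sum T_e$. The entry $S^m(p,f^mp)$ is zero or of the form $e^{-s\vartheta}$. Up to $O(1+m\theta^D)$, the number $\vartheta$ is the sum of $\Psi$ over the subpaths of the first $m$ edges of the itinerary of $p$. By Lemma~\ref{lem:psi}, $-C\leqslant\vartheta\leqslant Cm$ for large $D$. So this entry is $O(\rho^m)$, where $\rho=e^{C\eta}$. Choose $\eta$ so that $\rho^{4k+1}\theta<1$, and put $A(p)=(1+|p|)\rho^{|p|}$.

The matrix $S$ is nilpotent. Let $B=(1-S)^{-1}$ and $H=BT$. Then $\Delta_D=\det(1-H)$ and $G=(1-L)^{-1}=(1-H)^{-1}B$. We have $|H(p,p')|\leqslant CA(p)\delta(p')$ and $\sum_pA(p)\delta(p)\leqslant C$. Fredholm's expansions of the determinant and of the first minor, together with Hadamard's inequality, give
$$|\Delta_D|\leqslant C,\qquad\bigl|\Delta_D\cdot\bigl((1-H)^{-1}-1\bigr)(p,p')\bigr|\leqslant CA(p)\delta(p').$$
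Write $p\to p'$ when $p'=f^m(p)$ for some $m\geqslant1$. Let $\tilde\delta(p')$ be the sum of $\delta(p)\rho^{|p|}$ over the points $p$ such that $p=p'$ or $p\to p'$. It follows that
\begin{equation}\label{eq:prop}
|\Delta_D|\sum_{e,\,p''}|G(p,p'')|\,|L_e(p'',p')|\leqslant CA(p)\bigl(\mathbf 1_{p\to p'}+\tilde\delta(p')\bigr).
\end{equation}
Moreover, $\sum_p\tilde\delta(p)A(p)^{4k}\leqslant\sum_p\delta(p)A(p)^{4k+1}\leqslant C$.

By Lemma~\ref{lem:structure} and \eqref{eq:prop}, the product of $\Delta_D^r$ and of the $r$th trace of \eqref{eq:wick} at $t=1$ is at most
$$C\sum_\phi\ \sum_{p'_1,\dots,p'_r}\ \prod_{a=1}^rA(p'_{\phi(a)})\bigl(\mathbf 1_{p'_{\phi(a)}\to p'_a}+\tilde\delta(p'_a)\bigr).$$
Expand the product, and call $a$ a \emph{root} in a term that contains $\tilde\delta(p'_a)$. The relation $\to$ strictly lowers the depth, so it has no cycle. Hence, in a nonzero term, every other point lies on the forward orbit of a root $p'_b$. It has at most $A(p'_b)$ possible positions, and $A$ is at most $A(p'_b)$ there. Each term is therefore bounded by the product, over the roots, of $\sum_p\tilde\delta(p)A(p)^{2r}$. Since $r\leqslant2k$, this is bounded.
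\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are at most $C^n$ orbit sets of length $n$, and they satisfy $|\slk(O)|\leqslant Cn^2$, by Lemma~\ref{lem:shuffle}. By Lemma~\ref{lem:psi}, $g(O)=e^{-sT_D(O)}$, where $|T_D(O)-T(O)|\leqslant C\theta^D|O|$. So, for $\operatorname{Re}s$ large, the series $\mathcal Z_k(s)$ and $\mathcal Z_k^D(s,1)$ converge absolutely, and $\mathcal Z^D_k(s,1)\to\mathcal Z_k(s)$ as $D\to\infty$. In this region, $\Delta_D(s)=1/\mathcal Z_0^D(s,1)$ and $F_{k,D}(s)$ also converge.

By Lemma~\ref{lem:bound} and Vitali's theorem, $\Delta_D$ and $F_{k,D}$ converge on $\{\operatorname{Re}s>-\eta\}$ to holomorphic functions $\Delta_\infty$ and $F_k$. The function $F_k/\Delta_\infty^{2k+1}$ is a meromorphic extension of $\mathcal Z_k$.

At $s=0$, we have $g=1$, and the series of Lemma~\ref{lem:trace} is $Z_X(q,t)$ for every $D$. Hence $\Delta_\infty(0)=\Delta(1)=\pm h\ne0$. So the extension is holomorphic at $0$, and $\sum_k\mathcal Z_k(0)\hbar^k/k!=Z_X(e^\hbar,1)$. Proposition~\ref{prop:oh} gives the formula, with the sign of $\Delta(1)$. For $h=1$, this sign was computed in the proof of Theorem~\ref{thm:habiro}.
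\end{proof}

\end{document}
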